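\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathsf T}
\newcommand{\Hplane}{\mathbb H^2}
\newcommand{\Hor}{\mathcal H}
\newcommand{\Sch}{\mathcal S}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\smallsetminus}

\begin{document}

\title{Minimal Horocyclic Sets of Every Possible Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

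\begin{abstract}
We determine the possible Hausdorff dimensions of non-trivial minimal sets of the horocycle flow. On hyperbolic surfaces of critical exponent $\delta>0$ they form exactly the interval $[1,\min\{3,2+2\delta\}]$. All these values are attained by uniquely ergodic minimal sets on a single surface of the first kind, which may be chosen to cover any given closed surface. The same surface realizes every possible dimension of an ergodic Radon measure, jointly with every possible behavior under the geodesic flow. Moreover, every ergodic nonsingular flow appears there as the geodesic flow on a space of horocyclic ergodic components.
\end{abstract}

\maketitle

On a geometrically finite hyperbolic surface, a horocycle is either closed or dense in the non-wandering set. An ergodic invariant Radon measure is either carried by a closed horocycle or quasi-invariant under the geodesic flow \cite{He,Bur,Ro}. The second dichotomy persists on many surfaces of infinite type, among them all regular covers of closed surfaces \cite{LS,Sa,LL}. The first fails already for $\Z$-covers, where the orbit closures are fractal but have integer dimension \cite{FLM}. Most results on minimal sets in infinite type give conditions under which irregular orbit closures are not minimal \cite{Ma,Be,GS}.

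Dal'Bo, Farre, Landesberg and Minsky \cite{DFLM} found the first non-trivial minimal set. It carries an ergodic Radon measure that is singular to all of its geodesic translates. For each $\alpha\in(1,2)$ they also built a surface with an orbit closure of dimension $\alpha$. These orbit closures are not minimal, and all of their surfaces are of the second kind.

This leaves open how large a minimal set, or a measure violating the dichotomy, can be. We answer the question for every value of the critical exponent. In particular, every number in $[1,3]$, including $3$, is the dimension of a non-trivial minimal set.

\subsection*{Main Results}
Let $G=\PSL_2(\R)$ and let $\Gamma<G$ be discrete and torsion-free. We identify $G/\Gamma$ with the unit tangent bundle $\T^1\Sigma$ of the corresponding surface. The geodesic flow is the left action of $A=\{a_t=\mathrm{diag}(e^{t/2},e^{-t/2})\}$, and the horocycle flow is that of the lower unipotent group $N$. The \emph{critical exponent} of $\Sigma$ is the infimum of those $s$ with $\sum_{\gamma\in\Gamma}\|\gamma\|^{-2s}<\infty$. The surface is of the \emph{first kind} if the limit set of $\Gamma$ is all of $\partial\Hplane$.

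An $N$-minimal set is \emph{non-trivial} if it is neither a single orbit nor the whole non-wandering set. A \emph{non-trivial measure} is an $N$-invariant ergodic Radon measure that is not carried by a closed orbit. We write $\dim$ for Hausdorff dimension and put $\dim\mu=\inf\{\dim E:\mu(E)>0\}$.

If $\mu$ is ergodic, then $a_t\mu$ is either proportional or singular to $\mu$. The times $t$ at which it is proportional form a closed subgroup $H_\mu\le\R$. We say that $\mu$ has \emph{exponent} $s$ if
\begin{equation}\label{eq:exponent}
\mu(a_tE)=e^{(s-1)t}\mu(E)\qquad\text{for all Borel sets }E
\end{equation}
and all $t\in H_\mu$. When $H_\mu\neq\{0\}$ there is exactly one such $s$. Finally, set
\[ \alpha_\delta=\min\{3,\,2+2\delta\}. \]

\begin{theoremA}
Let $\Sigma_0$ be a closed orientable hyperbolic surface and let $0<\delta\le1$. There is a cover $\Sigma$ of $\Sigma_0$, of the first kind and of critical exponent $\delta$, with the following properties.
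\begin{enumerate}[leftmargin=*]
\item For every $\alpha\in[1,\alpha_\delta]$ there is a non-trivial $N$-minimal set $F\subset\T^1\Sigma$ with $\dim F=\alpha$. It is disjoint from $a_tF$ for all $t\ne0$. Up to scaling it carries a unique $N$-invariant Radon measure, which is non-trivial and has dimension $\alpha$.
\item For every closed subgroup $H\le\R$, every $\alpha\in[1+\dim H,\alpha_\delta]$ and every $s\ge\delta$, there is a non-trivial measure $\mu$ of full support and exponent $s$ with $\dim\mu=\alpha$ and $H_\mu=H$.
\item Let $s\ge\delta$ and let $(\varphi_t)$ be an ergodic nonsingular flow on a standard measure space. There is an $N$-invariant Radon measure $\mu$, satisfying \eqref{eq:exponent} for all $t\in\R$, such that almost no $N$-orbit is closed and the action of $A$ on the space of $N$-ergodic components of $\mu$ is isomorphic to $(\varphi_t)$.
\end{enumerate}
\end{theoremA}

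The ranges in (1) and (2) cannot be enlarged on any surface.

\begin{theoremB}
Let $\Sigma$ be a non-elementary hyperbolic surface of critical exponent $\delta$. Every non-trivial $N$-minimal set $F$ satisfies $1\le\dim F\le\alpha_\delta$. Every non-trivial measure $\mu$ satisfies $1+\dim H_\mu\le\dim\mu\le\alpha_\delta$, and if $H_\mu\ne\{0\}$ then its exponent is at least $\delta$.
\end{theoremB}

\begin{remarks*}\leavevmode
\begin{itemize}[leftmargin=*]
\item Theorem A(1) contains both parts of the main theorem of \cite{DFLM}. Indeed, its measures are conservative because they are ergodic and give no mass to any orbit. They are infinite by Ratner's classification of finite invariant measures \cite{Ra}.
\item The singularity of the measure in \cite{DFLM} comes from the disjointness of the translates of its support. Part (2) with $H=\{0\}$ gives singular measures of every admissible dimension for which almost every horocycle is dense.
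\item If every non-trivial measure on a surface is quasi-invariant under $A$, then only the one-point flow can occur in (3). By \cite{LS} this is the case for the regular covers of $\Sigma_0$.
\end{itemize}
\end{remarks*}

\subsubsection*{About the proof}
From \cite{DFLM}, which builds on examples of Bellis, we take the idea of offering a geodesic ray a sequence of optional crossings. Each crossing costs a prescribed \emph{slack}, and summable slacks lead to a minimal set. Here the $n$-th crossing is performed on a very large number of strands in parallel, by a separate generator for each pair of strands. The strands are arranged along a Cantor set of dimension $d$. When $d<2\delta$, the contribution of the new generators to the Poincar\'e series can be made small independently of their number. The base points of the horocycles then contribute $d$ to the dimension, and the slacks contribute any further amount in $[0,1]$.

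Groups of the first kind with small critical exponent go back to Patterson \cite{Pa}. Theorem B follows from standard arguments, and the new point is that it is sharp.

\section{Setup}

\subsection{The space of horocycles}
Let $\Hor=(\R^2\sm\{0\})/\pm1$. The map $Ng\mapsto g^{-1}\binom01$ identifies $N\backslash G$ with $\Hor$. There $\Gamma$ acts linearly, and $a_t$ acts as multiplication by $e^{t/2}$.

Closed $N$-invariant sets and $N$-invariant Radon measures $\mu$ on $G/\Gamma$ correspond to closed $\Gamma$-invariant sets and $\Gamma$-invariant Radon measures $m$ on $\Hor$. The correspondence respects closed orbits and minimality, and it identifies the algebras of invariant measurable sets. Locally it consists of taking the product with an interval of $N$, so it changes the dimensions of sets and of measures by exactly $1$. Since $a_t$ contracts $N$-orbits by $e^{-t}$, equation \eqref{eq:exponent} becomes $m(a_tE)=e^{st}m(E)$.

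We use the upper half-plane model. For $\zeta,u\in\R$ put $[\zeta,u]=\pm e^{u/2}\binom\zeta1$. Then
\begin{equation}\label{eq:action}
\gamma[\zeta,u]=[\gamma\zeta,\ u-\log\gamma'(\zeta)],\qquad a_t[\zeta,u]=[\zeta,u+t].
\end{equation}
The coordinate $u$ is bounded above on every compact subset of $\Hor$. We will also use Hedlund's criterion \cite{He}, \cite[Ch.~V]{Da}: if $\Gamma$ is of the first kind and $\Gamma v$ accumulates at the origin, then $\Gamma v$ is dense in $\Hor$.

\subsection{Proof of Theorem B}
The upper bound is the usual covering estimate for the big horospheric limit set, cf.\ \cite[Prop.~3.2]{FM}. Suppose that $\Gamma v$ is not closed in $\Hor$. Then for some $C\in\N$ there are infinitely many $\gamma\in\Gamma$ with $\|\gamma v\|\le C\|v\|$. For a given $\gamma$, this inequality confines the direction of $v$ to an arc of length $O(C/\|\gamma\|)$. Since $\sum_\gamma\|\gamma\|^{-r}<\infty$ for all $r>2\delta$, the directions lying in infinitely many of these arcs form a set of dimension at most $\min\{1,2\delta\}$. Hence the union of the non-closed $N$-orbits has dimension at most $\alpha_\delta$.

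This union contains every non-trivial minimal set. It also carries every non-trivial measure, because almost every orbit of an ergodic measure is dense in its support.

The lower bound $1$ is clear from $N$-invariance. Suppose now that $H_\mu\ne\{0\}$, and let $s$ be the exponent. Choose $t_0>0$ in $H_\mu$ and put $\bar m(E)=\int_0^{t_0}e^{-st}m(a_tE)\,dt$. Then $\bar m(a_tE)=e^{st}\bar m(E)$ for all $t$. In polar coordinates with $\|v\|=e^{u/2}$ we therefore have $d\bar m=e^{su}\,du\,d\lambda$, where $\lambda$ is a finite measure on $\partial\Hplane$. If $H_\mu=\R$, then $\bar m$ is a multiple of $m$, and so $\dim\mu\ge2$.

The $\Gamma$-invariance of $\bar m$ says that $\lambda(\gamma E)=\int_E|\gamma'|^s\,d\lambda$, with the derivative taken in the round metric. If $s=0$, then $\lambda$ is invariant. If $s<0$, then along some sequence in $\Gamma$ we have $|\gamma'|^s\to\infty$ off one point, so $\lambda$ is a point mass. Neither is possible for a non-elementary group. Thus $\lambda$ is a conformal measure of dimension $s>0$, and $s\ge\delta$ by Sullivan's theorem \cite{Su}. \qed

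\subsection{Schottky systems}
From now on $\delta\in(0,1]$ is fixed. For $E\subset G$ we write
\[ P_E(\zeta)=\sum_{\gamma\in E}\gamma'(\zeta)^\delta . \]
A \emph{Schottky system} is a finite set $\Sch\subset G$, made up of pairs $g\ne g^{-1}$, together with pairwise disjoint compact intervals $I_g\subset\R$ such that each $g\in\Sch$ maps $\partial\Hplane\sm I_{g^{-1}}$ onto the interior of $I_g$. We put $D(\Sch)=\R\sm\bigcup_gI_g$.

We recall the standard properties. The group $\langle\Sch\rangle$ is free, and a reduced word with leftmost letter $g$ maps $D(\Sch)$ into $I_g$. The translates of $D(\Sch)$ are pairwise disjoint and their union is dense. On each compact subset of $D(\Sch)$ we have $\gamma'\asymp\|\gamma\|^{-2}$, uniformly in $\gamma\in\langle\Sch\rangle$. In particular, if $P_{\langle\Sch\rangle}$ is finite at one point of $D(\Sch)$, then it is bounded on compact subsets of $D(\Sch)$.

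\begin{lemma}[Insertion Lemma]\label{lem:insert}
Let $\Sch,\Sch'$ be Schottky systems generating $\Delta,\Delta'$, and let $Q\subset D(\Sch)$ contain the intervals of $\Sch'$. Suppose that $P_\Delta\le B$ on $Q$, and that $P_{\Delta'\sm\{1\}}\le\kappa\le 1/(2B)$ on the intervals of $\Sch$. Then for all $E\subset\Delta'$ and $\zeta\in Q\cap D(\Sch')$,
\[ P_{\langle\Sch\cup\Sch'\rangle\sm\Delta E}(\zeta)\le B\,P_{\Delta'\sm E}(\zeta)+2B^2\kappa\,P_{\Delta'}(\zeta). \]
\end{lemma}

\begin{proof}
Write an element of $\langle\Sch\cup\Sch'\rangle$ as $h_kg_k\cdots h_0g_0$, with $h_i\in\Delta$ and $g_i\in\Delta'$, where only $h_k$ and $g_0$ may be trivial. When this word is applied to $\zeta$, each $h_i$ is evaluated at a point of $Q$, and each $g_i$ with $i\ge1$ is evaluated in an interval of $\Sch$. By the chain rule, the words with given $k$ and $g_0$ contribute at most $B^{k+1}\kappa^kg_0'(\zeta)^\delta$. Now sum over $k=0$ and $g_0\notin E$, and over $k\ge1$ and all $g_0$.
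\end{proof}

\subsection{Elements of a cocompact lattice}
Let $\Gamma_*<G$ be the fundamental group of $\Sigma_0$. The pairs of fixed points of its hyperbolic elements are dense in $\partial\Hplane\times\partial\Hplane$. Every $g\in G$ that moves $\infty$ has the form
\begin{equation}\label{eq:mobius}
g(\zeta)=q-\frac{r^2}{\zeta-p},\qquad p=g^{-1}\infty,\quad q=g\infty,\quad r>0 .
\end{equation}

\begin{lemma}\label{lem:pair}
For every $\theta>0$ there is $\theta'>0$ with the following property. If $J^0,J^1\subset\R$ are intervals of the same length $\rho$, then some $g\in\Gamma_*$ has $p$ in the middle third of $J^0$, $q$ in the middle third of $J^1$, and $\theta'\rho<r<\theta\rho$.
\end{lemma}

\begin{proof}
Let $I=(\frac13,\frac23)$ and $b_0,b_1\in G$. Take a hyperbolic $\gamma\in\Gamma_*$ with repelling point in $b_0I$ and attracting point in $b_1I$, and put $g_k=b_1^{-1}\gamma^kb_0$. For large $k$ we have $p_k,q_k\in I$. Moreover $r_k^2/p_k=g_k(0)-g_k(\infty)\to0$.

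So for some $\theta'>0$ the set $b_1^{-1}\Gamma_*b_0$ contains an element with $p,q\in I$ and $\theta'<r<\theta$. For fixed $\theta'$ this is an open condition on $(\Gamma_*b_0,\Gamma_*b_1)$. By compactness of $(\Gamma_*\backslash G)^2$, a single $\theta'$ works for all pairs. Now let $b_i$ be the increasing affine map from $[0,1]$ onto $J^i$.
\end{proof}

The next lemma will be used to fill up the limit set and to make the critical exponent exactly $\delta$.

\begin{lemma}\label{lem:fill}
Let $\delta'<\delta$, let $\kappa>0$, and let $V$ be a bounded open interval. There is a Schottky system in $\Gamma_*$ with intervals in $V$, whose group $\Delta'$ has critical exponent greater than $\delta'$ and satisfies $P_{\Delta'\sm\{1\}}\le\kappa$ on $\R\sm V$.
\end{lemma}

\begin{proof}
The critical exponents of the free convex cocompact subgroups of $\Gamma_*$ are dense in $[0,1]$, by a theorem of Bowen \cite[Thm.~1.4 and Rem.~1]{Bo}. Choose such a subgroup $\Delta$ with positive exponent in $(\delta',\delta)$. By \cite[Thm.~1]{But} it is a classical Schottky group, so it has generators pairing disjoint closed arcs of $\partial\Hplane$.

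Take a hyperbolic $b\in\Gamma_*$ with attracting point in $V$ and repelling point outside these arcs. Let $O$ be a compact neighborhood of the repelling point that misses the arcs. In the round metric, $\sum_{g\in\Delta}|g'|^\delta$ is bounded on $O$. For large $j$, the map $b^{-j}$ sends $\partial\Hplane\sm V$ into $O$ and $b^j$ sends the arcs into $V$, in both cases with derivative tending uniformly to $0$. The chain rule gives the claim for $\Delta'=b^j\Delta b^{-j}$ in the round metric. All the image points lie in $V$, so passing to Euclidean derivatives costs a factor depending only on $V$.
\end{proof}

\section{Construction of the Surface}

\subsection{Patterns}
Let $\N=\{1,2,\dots\}$, $X=\{0,1\}^\N$ and $d_*=\min\{1,2\delta\}$. A \emph{flip} is a map $\sigma:X\to X$ that changes a fixed finite set of coordinates. We write $x\sim y$ if $x$ and $y$ differ by a flip.

\begin{definition}
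A \emph{pattern} is a sequence $\omega=(d_n,\pi_n,\ell_n)_{n\in\N}$ such that:
\begin{itemize}[leftmargin=*]
\item $d_n\in\{jd_*/(n+1):1\le j\le n\}$;
\item $n\mapsto\pi_n$ is a permutation of $\N$ with $\pi_n\le2n$;
\item $\ell_n:X\to2^{-n}\Z\cap[-n,n]$ depends only on the coordinates with index in $[1,2n]\sm\{\pi_1,\dots,\pi_n\}$.
\end{itemize}
\end{definition}

The coordinate $x_{\pi_n}$ will decide whether the $n$-th crossing is taken, and $\ell_n(x)$ will be its slack. Permutations other than $\pi_n=n$ are needed only in Section~\ref{sec:flows}. The number $M_n$ of initial segments $\omega|n$ of length $n$ is finite. This lets us realize all patterns in one group.

Given a pattern, let $x^{(n)}$ be obtained from $x$ by setting the coordinates $\pi_1,\dots,\pi_n$ to $0$. Put
\[ L_n(x)=\sum_{j\le n}x_{\pi_j}\ell_j(x). \]
For $x\sim y$ put $L(x,y)=L_n(y)-L_n(x)$, where $n$ is any index with $x^{(n)}=y^{(n)}$. This does not depend on the choice of $n$. We omit $\omega$ from the notation throughout.

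\subsection{The induction}
We construct integers $0=k_0<k_1<\cdots$ and Schottky systems $\emptyset=\Sch_0\subset\Sch_1\subset\cdots$ in $\Gamma_*$. The groups $\Gamma_n=\langle\Sch_n\rangle$ will satisfy $-1\in D(\Sch_n)$ and $P_{\Gamma_n}(-1)<\infty$.

At each level $n$ we also construct finitely many disjoint compact intervals
\[ W_n(x)\subset[0,1]\cap D(\Sch_n), \]
called \emph{windows}. They are indexed by $\omega|n$ and the first $k_n$ coordinates of $x^{(n)}$. Their length $w_n$ depends only on $\omega|n$. We start with $W_0=[0,1]$. Suppose that level $n-1$ has been built.

\medskip\noindent\emph{Step 1: filling.}
Fix, once and for all, an enumeration $U_1,U_2,\dots$ of the open intervals with rational endpoints. Choose a bounded open interval $V$ inside a $\Gamma_{n-1}$-translate of $U_n$, with $\overline V\subset D(\Sch_{n-1})\sm\{-1\}$, and shorter than a quarter of every window of level $n-1$.

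In each $W_{n-1}(x)\sm V$ choose disjoint compact intervals $C_n(x)$ of length $w_{n-1}/(4M_n)$, one for each extension of $\omega|(n-1)$ to a segment $\omega|n$. We call them \emph{compartments}. Let $Q$ be the union of all compartments and the point $-1$.

Add to $\Sch_{n-1}$ a system given by Lemma~\ref{lem:fill} for $V$ and $\delta'=(1-\frac1n)\delta$. Call the result $\Sch_n^-$ and its group $\Gamma_n^-$. By Lemma~\ref{lem:insert}, applied to $Q\cup\overline V$ and $E=\{1\}$, we can arrange that
\begin{equation}\label{eq:filler}
P_{\Gamma_n^-\sm\Gamma_{n-1}}\le e^{-n}2^{-n-2}\quad\text{on }Q .
\end{equation}

\medskip\noindent\emph{Step 2: constants.}
Let $B=\sup_QP_{\Gamma_n^-}\in[1,\infty)$ and $\kappa=2^{-n-5}e^{-n}B^{-2}$. Each compartment $C$ determines a value $d(C)=d_n<2\delta$. Choose $0<\theta<e^{-n}/6$ with
\begin{equation}\label{eq:theta}
54\,\theta^{2\delta}\sum_C\frac1{1-2^{d(C)-2\delta}}\le\kappa .
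\end{equation}
Let $\theta'$ be given by Lemma~\ref{lem:pair}, and set
\[ \eta_n=2^{-n(k_{n-1}+1)},\qquad \eps_n=\tfrac12\eta_n\theta'e^{-n}. \]
None of these choices involves $k_n$. We now take an integer
\begin{equation}\label{eq:growth}
k_n\ge n\Big(k_{n-1}+(n+1)^2+\sum_{j\le n}\log_2\frac1{\eps_j}+\sum_{j\le n+1}\log_2(4M_j)\Big).
\end{equation}
In particular $k_n\ge2n$.

\medskip\noindent\emph{Step 3: crossings.}
In each compartment $C_n(x)$ perform $k_n-k_{n-1}$ steps of the Cantor construction that replaces an interval by its two end subintervals of relative length $2^{-1/d_n}<\frac12$. Let $J_n(x)$ be the resulting interval with binary address $(x_i)_{k_{n-1}<i\le k_n}$. We call it a \emph{site}. Its length is
\[ \rho_n=\frac{w_{n-1}}{4M_n}\,2^{-(k_n-k_{n-1})/d_n}. \]
Since $\pi_j\le k_{n-1}$ for $j<n$, the sites are indexed by $\omega|n$ and the first $k_n$ coordinates of $x^{(n-1)}$. They are pairwise disjoint.

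The sites fall into pairs $J^0,J^1$ whose indices differ only in the coordinate $\pi_n$, which equals $0$ for $J^0$ and $1$ for $J^1$. The number $\ell=\ell_n(x)$ depends only on the pair containing $J_n(x)$. Let $g=g_n(x)$ be an element given by Lemma~\ref{lem:pair} for this pair, written as in \eqref{eq:mobius}. With $\bar r=re^{\ell/2}$ and $w_n=\eps_n\rho_n$, define
\begin{gather*}
I_{g^{-1}}=[p-\bar r/2,\ p+\bar r/2],\qquad I_g=[q-2r^2/\bar r,\ q+2r^2/\bar r],\\
W_n(x)=[p+\bar r,\ p+\bar r+w_n].
\end{gather*}
Then $g$ maps the complement of $I_{g^{-1}}$ onto the interior of $I_g$. We have $w_n\le\eta_n\bar r/2$, and both $2\bar r$ and $2r^2/\bar r$ are less than $\rho_n/3$. So $I_{g^{-1}}$ and $W_n(x)$ are disjoint subintervals of $J^0$, and $I_g\subset J^1$.

Hence the elements $g_n(x)^{\pm1}$, over all pairs of sites, form a Schottky system $\Sch'$. The union $\Sch_n=\Sch_n^-\cup\Sch'$ is also a Schottky system, and $D(\Sch_n)$ contains $-1$ and the new windows. Since $g'(\zeta)=r^2/(\zeta-p)^2$, we have
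\begin{gather}
g_n(x)^{x_{\pi_n}}W_n(x)\subset J_n(x)\subset W_{n-1}(x),\label{eq:nested}\\
0\le-\log g_n(x)'-\ell_n(x)\le\eta_n\quad\text{on }W_n(x).\label{eq:slack}
\end{gather}

The following estimate completes the inductive step. Put
\[ E_n(x)=\Gamma_n\sm\big(\Gamma_{n-1}\cup\Gamma_{n-1}g_n(x)\big). \]

\begin{lemma}\label{lem:key}
We have $P_{E_n(x)}\le2^{-n}$ on $W_n(x)$, and $P_{\Gamma_n\sm\Gamma_{n-1}}(-1)\le2^{-n}$.
\end{lemma}

\begin{proof}
For $g\in\Sch'$ let $J(g)$ be the site containing $I_{g^{-1}}$. This is a bijection between $\Sch'$ and the sites of level $n$. We claim that
\begin{equation}\label{eq:letters}
\sum_{g\in\Sch':\ \zeta\notin J(g)}g'(\zeta)^\delta\le\kappa\qquad\text{for all }\zeta\in\R .
\end{equation}
Consider one compartment $C$, with $d=d(C)$ and sites of length $\rho$. Let $j\ge0$ be an integer. The Cantor intervals lying $\lceil jd\rceil$ generations above the sites have length at least $2^j\rho$, so at most three of them come within $2^j\rho$ of $\zeta$. Hence at most $6\cdot2^{jd}$ sites do. This bound also holds if there are fewer than $\lceil jd\rceil$ generations.

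If $J(g)\subset C$ and $\zeta\notin J(g)$, then the pole of $g$ is at distance at least $\rho/3$ from $\zeta$. This distance therefore lies in $[2^j\rho/3,2^j\rho]$ for some $j\ge0$, and then $g'(\zeta)\le9\theta^24^{-j}$. So $C$ contributes at most $\sum_{j\ge0}54\,\theta^{2\delta}2^{j(d-2\delta)}$. Now \eqref{eq:letters} follows from \eqref{eq:theta}.

Let $\Delta'=\langle\Sch'\rangle$, and apply a reduced word in $\Sch'$ to a point of $D(\Sch')$. After a letter $g$ the point lies in $J(g^{-1})$, so it lies outside the site of any letter that may come next. Iterating \eqref{eq:letters} gives $P_{\Delta'\sm\{1\}}\le2\kappa$ outside the sites. This applies at $-1$ and on the intervals of $\Sch_n^-$.

On $W_n(x)$, the only first letter not covered by \eqref{eq:letters} is $g=g_n(x)$, and there $g'\le e^n$. Thus
\[ P_{\Delta'\sm\{1,g\}}\le2\kappa(1+e^n)\le4e^n\kappa\quad\text{and}\quad P_{\Delta'}\le3e^n\qquad\text{on }W_n(x). \]
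By Lemma~\ref{lem:insert}, the elements of $\Gamma_n\sm\Gamma_n^-\{1,g\}$ contribute at most $16B^2e^n\kappa=2^{-n-1}$ on $W_n(x)$. The remaining elements of $E_n(x)$ lie in $(\Gamma_n^-\sm\Gamma_{n-1})\{1,g\}$. By \eqref{eq:filler} they contribute at most $(1+e^n)e^{-n}2^{-n-2}\le2^{-n-1}$. The estimate at $-1$ is the same, with $\{1\}$ in place of $\{1,g\}$.
\end{proof}

Let $\Gamma=\bigcup_n\Gamma_n<\Gamma_*$, and let $\Sigma$ be the corresponding cover of $\Sigma_0$.

\begin{prop}
The surface $\Sigma$ is of the first kind and has critical exponent $\delta$.
\end{prop}

\begin{proof}
By Step 1 the limit set meets every $U_n$, and the critical exponent exceeds $(1-\frac1n)\delta$ for every $n$. By Lemma~\ref{lem:key} we have $P_\Gamma(-1)\le2$. Since $\gamma'(-1)\ge\frac12\|\gamma\|^{-2}$, the critical exponent is at most $\delta$.
\end{proof}

\subsection{Coding}
Fix a pattern and put
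\[ h_n(x)=g_1(x)^{x_{\pi_1}}\cdots g_n(x)^{x_{\pi_n}}\in\Gamma_n . \]
The objects $h_n(x)$, $W_n(x)$ and $L_n(x)$ depend only on $x_1,\dots,x_{k_n}$. By \eqref{eq:nested}, \eqref{eq:slack} and $\sum\eta_n\le1$,
\begin{equation}\label{eq:distortion}
0\le-\log h_n(x)'-L_n(x)\le1\quad\text{on }W_n(x).
\end{equation}
The intervals $h_n(x)W_n(x)\subset[0,1]$ are nested. Since $\rho_n\le w_{n-1}/8$, each has length at most $e/8$ times that of the previous one. They therefore shrink to a point $\xi(x)$, which depends continuously on $x$. From the definitions,
\[ \xi(x)=h_n(x)\,\xi(x^{(n)}),\qquad \xi(x^{(n)})\in J_{n+1}(x)\subset W_n(x). \]

We collect the errors in \eqref{eq:slack} into the continuous function
\[ \Phi(x)=\sum_{n\ge1}x_{\pi_n}\Big(-\log g_n(x)'\big(\xi(x^{(n)})\big)-\ell_n(x)\Big)\in[0,1]. \]
The chain rule and the choice of $\eta_j$ give
\begin{equation}\label{eq:Phi}
\begin{gathered}
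\Phi(x)=-\log h_n(x)'\big(\xi(x^{(n)})\big)-L_n(x)+\Phi(x^{(n)}),\\
0\le\Phi(x^{(n)})\le\sum_{j>n}\eta_j\le2^{-nk_n}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:separate}
The map $\xi$ is injective. If $d_n\to d>0$ and $x,y$ first differ at the index $i$, then $|\xi(x)-\xi(y)|\ge2^{-i/d-o(i)}$, uniformly in $x$ and $y$.
\end{lemma}

\begin{proof}
Let $k_{n-1}<i\le k_n$. The points $\xi(x^{(n-1)})$ and $\xi(y^{(n-1)})$ lie in different children of one Cantor interval of Step 3. The length $l$ of that interval satisfies
\[ \log_2\frac1l=\sum_{j<n}\frac{k_j-k_{j-1}}{d_j}+\frac{i-1-k_{n-1}}{d_n}+\sum_{j<n}\log_2\frac1{\eps_j}+\sum_{j\le n}\log_2(4M_j). \]
Since $1/d_n\ge1+1/n$, the gap between the children is at least $(1-2^{-1/n})l\ge l/(2n)$. By \eqref{eq:distortion}, the map $h_{n-1}(x)=h_{n-1}(y)$ has derivative at least $e^{-n^2}$ on $W_{n-1}(x)$. So $|\xi(x)-\xi(y)|\ge e^{-n^2}l/(2n)>0$.

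By \eqref{eq:growth}, $n^2$ and the last two sums in the display are $o(i)$. If $d_n\to d>0$, the first two terms add up to $i/d+o(i)$.
\end{proof}

Define a continuous injection
\[ \Psi:X\times\R\to\Hor,\qquad\Psi(x,t)=[\xi(x),\ t+\Phi(x)], \]
and let $Z$ be its image. Note that $a_\tau\Psi(x,t)=\Psi(x,t+\tau)$.

\begin{lemma}[Orbit Lemma]\label{lem:orbit}\leavevmode
\begin{enumerate}[leftmargin=*]
\item The points $\Psi(x,t)$ and $\Psi(y,t')$ lie in the same $\Gamma$-orbit if and only if $x\sim y$ and $t'=t+L(x,y)$.
\item Every point of $\Gamma Z\sm Z$ has the form $\gamma\Psi(x,t)$, where $x=x^{(n)}$ and $\gamma\in E_n(x)$ for some $n\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:action} and \eqref{eq:Phi},
\begin{equation}\label{eq:equivariance}
\Psi(x,t)=h_n(x)\,\Psi\big(x^{(n)},t-L_n(x)\big).
\end{equation}
This gives the ``if'' part of (1). Conversely, suppose that $\gamma\Psi(x,t)=\Psi(y,t')$ with $\gamma\in\Gamma_n$. Then $h_n(y)^{-1}\gamma h_n(x)\in\Gamma_n$ maps $\xi(x^{(n)})$ to $\xi(y^{(n)})$. Both points lie in $D(\Sch_n)$, so this element is trivial. Hence $x^{(n)}=y^{(n)}$ and $t-L_n(x)=t'-L_n(y)$.

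For (2), take the least $n$ such that the point lies in $\Gamma_nZ$. By \eqref{eq:equivariance} it equals $\gamma\Psi(x,t)$ with $\gamma\in\Gamma_n$ and $x=x^{(n)}$. Applying \eqref{eq:equivariance} to $x$ with the coordinate $\pi_n$ flipped shows that $g_n(x)\Psi(x,t)\in Z$. The minimality of $n$ now forces $\gamma\in E_n(x)$.
\end{proof}

\section{Minimal Sets and Invariant Measures}

\subsection{Invariant measures}
The Orbit Lemma reduces the dynamics on $\Gamma Z$ to a skew product over the flips. Lemma~\ref{lem:key} ensures that the measures obtained from it are locally finite.

\begin{prop}\label{prop:measure}
Fix a pattern, a number $s\ge\delta$, and a closed subgroup $H\le\R$ with Haar measure $d\tau$. Let $\nu$ be a probability measure on $X$ that is quasi-invariant under flips. Let $\psi:X\to\R$ be a Borel function with $\int e^{-s\psi}d\nu<\infty$, and put
\[ c(x,y)=L(x,y)-\psi(y)+\psi(x). \]
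Suppose that for every flip $\sigma$ and almost every $x$,
\[ c(x,\sigma x)\in H\qquad\text{and}\qquad\frac{d\nu\circ\sigma}{d\nu}(x)=e^{-s\,c(x,\sigma x)} . \]
Let $m_0$ be the image of $\nu\otimes e^{s\tau}d\tau$ under the map $(x,\tau)\mapsto\Psi(x,\psi(x)+\tau)$. Then $m_0$ extends to a $\Gamma$-invariant Radon measure $m$ on $\Hor$, carried by $\Gamma Z$, with the following properties.
\begin{enumerate}[leftmargin=*]
\item $m(a_tE)=e^{st}m(E)$ for $t\in H$, and $a_tm\perp m$ for $t\notin H$.
\item Modulo null sets, the $\Gamma$-invariant subsets of $\Hor$ correspond $H$-equivariantly to the subsets of $X\times H$ that are invariant under all the maps
\[ \hat\sigma(x,\tau)=(\sigma x,\ \tau+c(x,\sigma x)). \]
\end{enumerate}
\end{prop}

\begin{proof}
The maps $\hat\sigma$ preserve $\nu\otimes e^{s\tau}d\tau$. So the maps $\Psi(x,t)\mapsto\Psi(\sigma x,t+L(x,\sigma x))$ preserve $m_0$. By Lemma~\ref{lem:orbit}(1), for each $\gamma\in\Gamma$ the set $Z\cap\gamma^{-1}Z$ splits into countably many Borel pieces, on each of which $\gamma$ agrees with one of these maps. Hence the measures $\gamma_*m_0$ on the sets $\gamma Z$ agree on overlaps, and they define an invariant measure $m$ on $\Gamma Z$.

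Statement (2) follows by restricting invariant sets to $Z$. Statement (1) is clear for $m_0$. It passes to $m$ because $Z$ is $A$-invariant and $A$ commutes with $\Gamma$.

It remains to prove local finiteness. There is a constant $C$ such that $\int_{H\cap(-\infty,b]}e^{s\tau}d\tau\le Ce^{sb}$ for all $b\in\R$. If $x=x^{(n)}$, then $\xi(x)\in W_n(x)$, so Lemma~\ref{lem:key} and $s\ge\delta$ give $\sum_{\gamma\in E_n(x)}\gamma'(\xi(x))^s\le2^{-n}$. Using Lemma~\ref{lem:orbit}(2), \eqref{eq:action} and $\Phi\ge0$, we obtain
\begin{align*}
m\{u\le b\}&\le Ce^{sb}\int e^{-s\psi(x)}\Big(1+\sum_{n:\,x=x^{(n)}}\ \sum_{\gamma\in E_n(x)}\gamma'(\xi(x))^s\Big)d\nu(x)\\
&\le2Ce^{sb}\int e^{-s\psi}d\nu<\infty .\qedhere
\end{align*}
\end{proof}

\subsection{Minimal sets}
The hypothesis of the next proposition plays the role of the summability condition in \cite{DFLM}. Let $\nu_0$ be the $(\frac12,\frac12)$-Bernoulli measure on $X$.

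\begin{prop}\label{prop:minimal}
Consider a pattern in which $\pi_n=n$ and the $\ell_n$ are non-negative constants with $\sum\ell_n<\infty$. Put $\psi(x)=\sum\ell_nx_n$ and
\[ K=\{\Psi(x,\psi(x)):x\in X\}. \]
Then $\Gamma K$ is closed and $\Gamma$-minimal. It contains uncountably many orbits and is disjoint from $a_t\Gamma K$ for $t\ne0$. Up to scaling it carries exactly one invariant Radon measure, whose restriction to $K\cong X$ is $\nu_0$.
\end{prop}

\begin{proof}
Here $L(x,y)=\psi(y)-\psi(x)$. By Lemma~\ref{lem:orbit}(1) we have $\Gamma K\cap Z=K$, and the $\Gamma$-orbits meet $K\cong X$ in the classes of $\sim$. There are uncountably many classes and each is dense in $X$. So every orbit in $\Gamma K$ is dense in $\Gamma K$. For $t\ne0$ we have $a_tK\subset Z\sm K$, which gives the disjointness.

To see that $\Gamma K$ is closed, consider a point of $\Gamma K\sm K$ with $u\le b$. By Lemma~\ref{lem:orbit}(2) it equals $\gamma\Psi(x,\psi(x))$, with $\xi(x)\in W_n(x)$ and $\gamma\in E_n(x)$. By \eqref{eq:action} we have $\gamma'(\xi(x))\ge e^{-b}$. Lemma~\ref{lem:key} then gives $2^n\le e^{\delta b}$. For each such $n$, only finitely many $\gamma\in\Gamma_n$ have derivative at least $e^{-b}$ somewhere on the windows of level $n$. So the intersection of $\Gamma K$ with any compact set is contained in finitely many translates of the compact set $K$.

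An invariant Radon measure exists by Proposition~\ref{prop:measure}, with $H=\{0\}$ and $\nu=\nu_0$. Any invariant Radon measure on $\Gamma K$ is determined by its restriction to $K$. That restriction is a finite flip-invariant measure on $X$, and hence a multiple of $\nu_0$.
\end{proof}

\section{Hausdorff Dimension}

In this section we fix $d\in[0,d_*]$ and $\beta\in[0,1]$. We consider only patterns with $\pi_n=n$ and $d_n\to d$. Such sequences $(d_n)$ exist for every $d$.

\subsection{The error term}
We first show that $\Phi$ varies very little at suitable scales.

\begin{lemma}\label{lem:regular}
Let $j=\lceil d_{n+1}nk_n\rceil$, so that $k_n+j\le k_{n+1}$ by \eqref{eq:growth}. If $x$ and $y$ agree in the first $k_n+j$ coordinates, then
\[ |\xi(x)-\xi(y)|\le3\cdot2^{-nk_n}\qquad\text{and}\qquad|\Phi(x)-\Phi(y)|\le3\cdot2^{-nk_n}. \]
\end{lemma}

\begin{proof}
The two points share $h=h_n$, $W=W_n$ and $L_n$. The points $\xi(x^{(n)})$ and $\xi(y^{(n)})$ lie in one Cantor interval of generation $j$ inside $W$. Their distance is therefore at most $w_n2^{-j/d_{n+1}}\le w_n2^{-nk_n}$.

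By \eqref{eq:distortion} and $hW\subset[0,1]$, we have $h'\le e/w_n$ on $W$. This gives the first bound. Since $h$ is a M\"obius map, $(h')^{-1/2}$ is affine on $W$, and by \eqref{eq:distortion} its maximum is less than twice its minimum. So $\log h'$ is $(2/w_n)$-Lipschitz on $W$. The second bound now follows from \eqref{eq:Phi}.
\end{proof}

\subsection{The slacks}
Let
\[ S=\N\cap\bigcup_{q\in\N}(q^2,\ q^2+2\beta q], \]
so that $|S\cap[1,t]|=\beta t+o(t)$. Binary digits are permitted in long runs, which keeps the dimension from growing under sums. This idea goes back to Erd\H os and Volkmann \cite{EV}.

Write each index as $i=k_{n-1}+j$ with $1\le j\le k_n-k_{n-1}$, and set
\[ b_i=\begin{cases}2^{-j}&\text{if }j\in S\text{ and }j>n,\\0&\text{otherwise,}\end{cases}\qquad\qquad\psi_\beta(x)=\sum_ib_ix_i . \]
Then $\sum b_i\le1$, and the constant $b_i$ is an admissible choice of $\ell_i$. We call the indices with $j\le n$ \emph{spare}. We write $i_n=k_{n-1}+1$ for the first spare index of the $n$-th block.

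\begin{lemma}\label{lem:cover}
The set $\psi_\beta(X)$ can be covered by $2^{\beta t+o(t)}$ intervals of length $2^{-t}$.
\end{lemma}

\begin{proof}
We have $\psi_\beta(x)=\sum_{j\in S}z_j2^{-j}$ with integers $0\le z_j<j$, since only the blocks $n<j$ contribute to $z_j$. The terms with $q^2<j\le q^2+2\beta q$ add up to a multiple of $2^{-q^2-\lfloor2\beta q\rfloor}$ lying in $[0,(q+1)^22^{-q^2})$. So their sum takes at most $(q+1)^22^{2\beta q}$ values. The product of these bounds over $q\le q_0=\lceil\sqrt t\,\rceil$ is $2^{\beta t+o(t)}$. The remaining terms add up to at most $\sum_{j>(q_0+1)^2}j2^{-j}\le2^{-q_0^2}\le2^{-t}$.
\end{proof}

In the next proposition, the case $R=0$ and $\nu=\nu_0$ suffices for Theorem A(1).

\begin{prop}\label{prop:dimension}
Let $\nu$ be a product probability measure on $X$ in which all coordinates other than the $i_n$ are unbiased. Let $R$ be a Borel function of the spare coordinates. Assume that $R$ is either integer-valued, or of the form $\sum_nr_nx_{i_n}$ with $|r_n|\le2^{-i_n}$ for large $n$. Put
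\[ \Xi(x)=\Psi\big(x,\psi_\beta(x)+R(x)\big). \]
Then $\dim\xi(X)\le d$ and $\dim\Xi(X)\le d+\beta$. Moreover, every Borel set of dimension less than $d+\beta$ is null for $\Xi_*\nu$.
\end{prop}

\begin{proof}
We work in the coordinates $(\zeta,u)$, in which $\Xi=(\xi,\ \Phi+\psi_\beta+R)$.

\emph{Upper bounds.} Take $t=nk_n$. By Lemma~\ref{lem:regular}, the image of $(\xi,\Phi)$ is covered by
\[ 2^{k_n+\lceil d_{n+1}t\rceil}=2^{dt+o(t)} \]
squares of side $3\cdot2^{-t}$. Letting $n\to\infty$ gives $\dim\xi(X)\le d$.

If $R=\sum r_jx_{i_j}$, then for large $n$ the coordinates $i_1,\dots,i_{n+1}$ determine $R$ up to $2^{-k_{n+1}}\le2^{-t}$. Together with Lemma~\ref{lem:cover}, this gives a cover of $\Xi(X)$ by $2^{(d+\beta)t+o(t)}$ sets of diameter $O(2^{-t})$. So $\dim\Xi(X)\le d+\beta$. If $R$ is integer-valued, then $\Xi(X)$ lies in countably many translates of the set obtained for $R=0$, and the same bound holds.

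\emph{Lower bound.} Fix $\eps>0$. Let $t$ be a large integer and define $n$ by $k_{n-1}<t\le k_n$, so that $n=o(t)$. Let $Y\subset X$ be the preimage under $\Xi$ of a square of side $2^{-t}$ with sides parallel to the axes.

Put $l=\max\{0,\lfloor(d-\eps)t\rfloor\}\le k_n$. All points of $Y$ have the same first $l$ coordinates. This follows from Lemma~\ref{lem:separate} if $d>0$, and is vacuous if $d=0$. The corresponding cylinder has measure at most $2^{n-l}$, since at most $n$ of these coordinates are biased.

Next consider the following indices, which lie two blocks further on:
\[ T=\{k_{n+1}+j:\ j\in S,\ n+2<j\le t\}\subset(k_{n+1},k_{n+2}]. \]
None of them is spare, and $|T|=\beta t+o(t)$. Fix all coordinates outside $T$. Then $R$ is constant. By Lemma~\ref{lem:regular}, $\Phi$ varies by at most $3\cdot2^{-nk_n}\le3\cdot2^{-t}$. So membership in $Y$ confines $\psi_\beta$ to an interval of length $4\cdot2^{-t}$. On the other hand, the $2^{|T|}$ choices of the coordinates in $T$ are equally likely, and they give values of $\psi_\beta$ that are at least $2^{-t}$ apart. At most five of these choices lie in $Y$. By Fubini's theorem,
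\[ \nu(Y)\le5\cdot2^{-|T|}\,2^{n-l}\le2^{-(d+\beta-2\eps)t} \]
for all large $t$, uniformly in the square. The mass distribution principle finishes the proof.
\end{proof}

\subsection{Proof of Theorem A(1)}
Since $\alpha_\delta=2+d_*$, we can write $\alpha=1+d+\beta$ with $d\in[0,d_*]$ and $\beta\in[0,1]$. Take a pattern with $\pi_n=n$, $d_n\to d$ and $\ell_i=b_i$.

Let $F\subset\T^1\Sigma$ correspond to the set $\Gamma K$ of Proposition~\ref{prop:minimal}. It is minimal and is not a single orbit. It is disjoint from its geodesic translates, so it is not the non-wandering set. Its invariant Radon measure is unique up to scaling, hence ergodic. This measure gives no mass to any orbit, because $\nu_0$ has no atoms. By Proposition~\ref{prop:dimension} with $R=0$, both $\Gamma K$ and its invariant measure have dimension $d+\beta$. So $F$ and its measure have dimension $\alpha$. \qed

\subsection{Proof of Theorem A(2)}
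Write $\alpha=1+d+\beta$ as before, choosing $\beta=1$ if $H=\R$. We keep $\ell_i=b_i$ for $i\notin\{i_1,i_2,\dots\}$ and change only the slacks $\ell_{i_n}$. In both cases below we apply Proposition~\ref{prop:measure} with $\psi=\psi_\beta+R$.

\medskip\noindent\emph{Case 1: $H=\{0\}$.}
Take $\nu=\nu_0$ and
\[ \ell_{i_n}(x)=-\prod_{j=2}^nx_{k_{n-1}+j},\qquad R(x)=-\sum_{n\ge1}\prod_{j=1}^nx_{k_{n-1}+j}. \]
The products in $R$ are independent, and the $n$-th equals $1$ with probability $2^{-n}$. So the sum is finite outside a flip-invariant null set, on which we put $R=0$. The function $R$ is not essentially bounded below, but
\[ \int e^{-sR}d\nu=\prod_n\big(1+2^{-n}(e^s-1)\big)<\infty . \]
We have $c=0$ almost everywhere, so Proposition~\ref{prop:measure} applies. The resulting measure $m$ is ergodic by Kolmogorov's zero--one law.

\medskip\noindent\emph{Case 2: $H\neq\{0\}$.}
If $H=t_0\Z$, put $c_n=t_0$ for all $n$. If $H=\R$, let $c_n$ alternate between $1$ and $\sqrt2$. Let $\ell_{i_n}$ be a point of $2^{-i_n}\Z\cap[-i_n,i_n]$ nearest to $c_n$, and put $R(x)=\sum_n(\ell_{i_n}-c_n)x_{i_n}$. Then
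\[ c(x,y)=\sum_nc_n(y_{i_n}-x_{i_n})\in H . \]
Let $\nu$ be the product measure with $\nu\{x_{i_n}=1\}=e^{-sc_n}\nu\{x_{i_n}=0\}$ and all other coordinates unbiased. Again Proposition~\ref{prop:measure} applies.

To prove ergodicity, let $f$ be a bounded function on $X\times H$ that is invariant under all the maps $\hat\sigma$. Sort the coordinates by their coefficient in $c$. This gives two or three infinite classes, each identically distributed. Exchanging two coordinates of one class does not change $\tau$. By the Hewitt--Savage zero--one law, $f$ therefore depends only on $\tau$. It is then invariant under translation by each $c_n$. These numbers generate a dense subgroup of $H$, so $f$ is constant.

\medskip
In both cases $m$ has no atoms. So the corresponding measure $\mu$ is non-trivial, and it has $H_\mu=H$ and exponent $s$. Also $m_0\{u<b\}>0$ for every $b\in\R$, and $\xi(X)\subset[0,1]$. Thus $m$ charges every neighborhood of the origin. By ergodicity almost every orbit accumulates at the origin, and by Hedlund's criterion it is dense. Hence $\mu$ has full support.

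Finally, $m_0=\int_He^{s\tau}(a_\tau)_*\Xi_*\nu\,d\tau$. By Proposition~\ref{prop:dimension}, $m_0$ vanishes on Borel sets of dimension less than $d+\beta$, and hence so does $m$. If $H$ is discrete, then $m$ is carried by countably many diffeomorphic images of $\Xi(X)$. If $H=\R$, then $m$ is carried by $\Gamma Z$, whose dimension is at most $d+1=d+\beta$. Thus $\dim m=d+\beta$ and $\dim\mu=\alpha$. \qed

\section{The Geodesic Flow on Ergodic Components}\label{sec:flows}

\subsection{Associated flows}
Let a countable group act ergodically and nonsingularly on a standard probability space $(Y,\lambda)$. Its Maharam extension is the action
\[ (y,\tau)\mapsto\Big(\sigma y,\ \tau-\log\frac{d\lambda\circ\sigma}{d\lambda}(y)\Big) \]
on $Y\times\R$. Translations in $\tau$ act on the ergodic components of this extension, and that action is the \emph{associated flow}. It depends only on the orbit relation and the measure class. It does not change when the relation is restricted to a set of positive measure.

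We use two known results. First, every ergodic nonsingular flow on a standard measure space is the associated flow of some ergodic nonsingular transformation (\cite{Kr}; see also the survey \cite{DS}). Second, the orbit relation of a Borel automorphism is isomorphic to the restriction of $\sim$ to a Borel subset of $\{0,1\}^\N$ \cite[Thms.~5.1 and~7.1]{DJK}.

\begin{lemma}\label{lem:flow}
Every ergodic nonsingular flow on a standard measure space is the associated flow of the group of flips of $Y=\{0,1\}^\N$, for some ergodic quasi-invariant probability measure whose Radon--Nikodym derivatives are all locally constant.
\end{lemma}

\begin{proof}
Realize the flow by a transformation and embed its orbit relation in $\sim$. Then take a convex combination, with positive weights, of all flips of the image measure. This gives an ergodic quasi-invariant probability measure $\lambda$ with the required associated flow. We now modify $\lambda$ within its class.

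Let $p_i(y)\in(0,1)$ be the conditional probability of $y_i$ given $(y_j)_{j>i}$. Choose a function $\tilde p_i:Y\to(0,1)$ of finitely many coordinates, all of index at least $i$, which sums to $1$ over the two values of $y_i$ and satisfies
\[ \lambda\{|\log(\tilde p_i/p_i)|>2^{-i}\}<2^{-i}. \]
By the Borel--Cantelli lemma, $\Pi=\prod_i\tilde p_i/p_i$ converges almost everywhere to a positive limit. The partial products have integral $1$, so $\Pi$ is integrable by Fatou's lemma.

Let $\sigma$ be a flip that changes only coordinates of index at most $n$. Its derivative with respect to $\lambda$ is $\prod_{i\le n}p_i(\sigma y)/p_i(y)$. So its derivative with respect to $\Pi\lambda$ is $\prod_{i\le n}\tilde p_i(\sigma y)/\tilde p_i(y)$, which is locally constant. It remains to normalize $\Pi\lambda$.
\end{proof}

\subsection{Proof of Theorem A(3)}
Apply Lemma~\ref{lem:flow} to the flow $(\varphi_{t/s})$, and call the resulting measure $\lambda$. Let $\sigma_i$ be the flip of the $i$-th coordinate, and put
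\[ f_i(y)=-\frac1s\log\frac{d\lambda\circ\sigma_i}{d\lambda}(0,\dots,0,y_{i+1},y_{i+2},\dots). \]
This is a function of $y_{i+1},\dots,y_{l_i}$ for some $l_i>i$. By the chain rule, every flip $\sigma$ satisfies
\begin{equation}\label{eq:cocycle}
-\frac1s\log\frac{d\lambda\circ\sigma}{d\lambda}(y)=\sum_i\big((\sigma y)_if_i(\sigma y)-y_if_i(y)\big).
\end{equation}

We store $y$ in the odd coordinates of $X$, by $y_i=x_{2i-1}$. The crossing for $y_i$ is postponed until $f_i$, after rounding, is an admissible slack. Precisely, choose integers $n_i\ge\max\{l_i,\|f_i\|_\infty\}$ with $n_{i+1}\ge n_i+2$. Put $\pi_{n_i}=2i-1$, and let $\ell_{n_i}(x)$ be $f_i(y)$ rounded to a nearest multiple of $2^{-n_i}$. For the remaining $n$, let $\pi_n$ run through the even numbers in increasing order, and put $\ell_n=0$. With any admissible choice of $(d_n)$, this is a pattern.

Let $\nu$ be the product of $\lambda$ on the odd coordinates and the unbiased Bernoulli measure on the even coordinates. The function
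\[ \psi(x)=\sum_iy_i\big(\ell_{n_i}(x)-f_i(y)\big) \]
is bounded. The corresponding cocycle $c$ is the right-hand side of \eqref{eq:cocycle}. So Proposition~\ref{prop:measure} applies with $H=\R$. It yields a Radon measure $\mu$ satisfying \eqref{eq:exponent} for all $t$.

Flips of even coordinates have $L=c=0$. Hence every $\Gamma$-orbit meeting $Z$ has uncountable closure, and almost no $N$-orbit is closed. For the same reason, and by the zero--one law, an invariant subset of $X\times\R$ does not depend on the even coordinates, up to a null set. By \eqref{eq:cocycle}, the map $(x,\tau)\mapsto(y,s\tau)$ identifies these sets with the invariant sets of the Maharam extension of $\lambda$. Under this identification $a_t$ becomes translation by $st$, which acts as $\varphi_t$. \qed

\end{document}
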